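\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Bochner--Riesz summability in planar domains:\\ counterexamples and a characterization of the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded connected open set with $C^\infty$ boundary, and let $\Delta$ be its Laplacian with Dirichlet boundary condition. Given an orthonormal basis of eigenfunctions, $-\Delta e_j=\lambda_j^2e_j$, the Riesz means of order $\delta$ are
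\[
S^\delta_\lambda f=\sum_{\lambda_j<\lambda}\Big(1-\frac{\lambda_j^2}{\lambda^2}\Big)^\delta\langle f,e_j\rangle e_j .
\]
In the whole plane, the corresponding means converge in $L^4$ for every $\delta>0$. We shall prove that this remains true when $\Omega$ is a disc, and that it is false in every other domain. We also find the best result which is valid in all domains.

\begin{dfn}
For $1\le p\le\infty$, the \emph{critical index} $\delta_\Omega(p)$ is the infimum of the $\delta>0$ such that $\sup_{\lambda>0}\|S_\lambda^\delta\|_{L^p\to L^p}<\infty$. With $\beta=|\frac12-\frac1p|$, we set
\[
\delta_0(p)=\max\Big(0,\,2\beta-\frac12\Big),\qquad \delta_1(p)=\max\Big(\frac23\beta,\,2\beta-\frac12\Big).
\]
\end{dfn}

For $p<\infty$, the uniform bound is equivalent to the convergence $S^\delta_\lambda f\to f$ for all $f\in L^p$. By duality $\delta_\Omega(p)=\delta_\Omega(p')$, and by Stein's interpolation theorem $\delta_\Omega$ is a convex function of $1/p$. The function $\delta_0$ is the critical index of $\R^2$. Here is the main result.

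\begin{thm}\label{thm1}
One has $\delta_\Omega=\delta_0$ if and only if $\Omega$ is a disc. More precisely:
\begin{enumerate}
\item If $\Omega$ is a disc, then $\delta_\Omega(p)=\delta_0(p)$ for all $1\le p\le\infty$.
\item If $\Omega$ is not a disc, then $\delta_\Omega(p)>0$ for all $p>10/3$, in particular for $p=4$.
\item If $\Omega$ is not convex, or if it has a hyperbolic periodic billiard trajectory, then $\delta_\Omega(p)>0$ for all $p\ne2$.
\end{enumerate}
\end{thm}

\begin{rmq}
The loss is caused by the billiard flow over times which grow with the frequency. In $L^4$, summability of every positive order tolerates a linear growth of Jacobi fields, which is what happens in the disc. We show that every other convex table has a trajectory along which they grow at least like $t^{3/2}$. Part 3 applies for instance to all non-circular ellipses, although their billiard is integrable.
\end{rmq}

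Let us recall what is known. In $\R^2$ the condition $\delta\geq\delta_0(p)$ is necessary (Herz \cite{herz}) and $\delta>\delta_0(p)$ is sufficient (Carleson and Sj\"olin \cite{cs}, see also H\"ormander \cite{ho}). By transplantation \cite{kst}, $\delta_\Omega\ge\delta_0$ in every domain. On closed surfaces Sogge \cite{so87} obtained the Euclidean index for $p\ge6$ from spectral cluster estimates, and he treated $p=\infty$ on manifolds with boundary in \cite{so02}. In the presence of a boundary the sharp cluster estimates are due to Smith and Sogge \cite{smso}: on any compact surface with boundary,
\begin{equation}\label{cluster}
\|1_{[\lambda,\lambda+1]}(\sqrt{-\Delta})\|_{L^2\to L^p}\lesssim\lambda^{\delta_1(p)},\qquad 2\le p\le\infty,\quad\lambda\ge1 .
\end{equation}
Together with Sogge's argument, recalled in Section \ref{appmult}, these results give the following.

\begin{prop}\label{known}
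In every domain, $\delta_0(p)\le\delta_\Omega(p)\le\delta_1(p)$.
\end{prop}

The two bounds agree for $p\ge8$. For $2<p<8$ we know of no smooth domain in which the index had been determined. In the disc, earlier results use mixed norms which are $L^2$ in the angular variable, see Balodis and C\'ordoba \cite{bc}.

The exponent $\frac23\beta$ in \eqref{cluster} comes from whispering gallery modes, which live within distance $\lambda^{-2/3}$ of a convex boundary \cite{gr}. Ivanovici \cite{iv} showed that these modes force a loss in the Strichartz estimates for the Schr\"odinger equation, and that multiply reflected cusps force a loss for the wave equation. Ivanovici, Lebeau and Planchon then found the exact loss in the dispersive estimate \cite{ilp1}, stronger counterexamples \cite{ilp2} and improved positive results \cite{ilp3}. One might therefore expect a convex boundary to spoil the Carleson--Sj\"olin theorem as well. Part 1 of Theorem \ref{thm1} shows that convexity alone does not. To defeat an $L^p\to L^p$ bound, a wave has to change its concentration, and a gallery mode in the disc never does.

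Things are different when a gallery mode can leave the boundary. This leads to our second result, which shows that the upper bound in Proposition \ref{known} cannot be improved for any $p$.

\begin{thm}\label{thm2}
There exists a smooth bounded planar domain with $\delta_\Omega(p)=\delta_1(p)$ for all $1\le p\le\infty$.
\end{thm}

\begin{rmq}
Thus both ends of the interval $[\delta_0(p),\delta_1(p)]$ are attained. We do not compute $\delta_\Omega$ for an arbitrary given domain, and we do not discuss the endpoint $\delta=\delta_\Omega(p)$.
\end{rmq}

Several ideas are borrowed. The Gaussian beams of Section \ref{beams} are the classical ones \cite{ra}. Section \ref{billiard} uses weak KAM solutions \cite{fa}, and its final computation is Bialy's adaptation \cite{bi} of an argument of E.~Hopf. The model equation of Section \ref{inflection} is Popov's \cite{po}. Its scattering theory is studied in \cite{bs,sk}, and we prove directly the little that we need.

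Here is the plan. Section \ref{disc} treats the disc. In Section \ref{beams} we obtain lower bounds from beams with many reflections, and in Section \ref{billiard} we finish the proof of Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{inflection}. Auxiliary results are gathered in the Appendix.

Throughout, $\lambda$ is large and
\[
A=\frac{-\Delta-\lambda^2}{2\lambda}.
\]
Apart from $A$, $\lambda$, $p$ and $\beta$, notation is local to each section.

\section{Whispering gallery modes in the disc}\label{disc}

In this section $\Omega$ is the unit disc and $\|\cdot\|$ is the operator norm on $L^4$. We use polar coordinates $(r,\theta)$, and $n\in\Z$ is the variable dual to $\theta$. For an interval $I$, we write $\Pi_I$ for the projection on the angular frequencies $n\in I$. We shall often use Stechkin's theorem: a sequence whose supremum and total variation are at most $V$ is a multiplier of $L^4(\T)$ with norm $\lesssim V$. In particular $\|\Pi_I\|\lesssim1$.

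Our goal is the following estimate, which is uniform down to arbitrarily narrow spectral windows.

\begin{prop}\label{window}
Let $\chi\in C_0^\infty(-1,1)$ and $\epsilon>0$. For $0<w\le c\lambda$, where $c$ is a small absolute constant, one has $\|\chi(A/w)\|\lesssim(\lambda/w)^\epsilon$.
\end{prop}

It will follow from bounds on $R(z)=(-\Delta-z^2)^{-1}$, for $v=\im z>0$.

\subsection{Glancing frequencies}

\begin{lemma}\label{glancing}
Let $1\le M\le\lambda/2$, $|z-\lambda|\le M$ and $I=[\lambda-M,\lambda+M]$. Then
\[
\|R(z)\Pi_I\|\lesssim (M/v)^4(\lambda M)^{-1}.
\]
\end{lemma}

\begin{proof}
With $r=e^{-t}$, the equation $(-\Delta-z^2)u=f$ becomes
\[
(-\partial_t^2+V_n)u_n=e^{-2t}f_n,\qquad V_n=n^2-z^2e^{-2t},\qquad t>0,\quad u_n(0)=0 .
\]
Let $n\in I$ be real. Put $\tau=(\lambda M)^{-1/2}$ and $K=CM/v$. If $C$ is large,
\[
\re\big((1+iK)V_n\big)\gtrsim\lambda Me^{-2t}+n^2(1-e^{-2t})\gtrsim\tau^{-2}.
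\]
Let $G_n(t,t')$ be the Green function, and $\tilde G=e^\phi G_n(\cdot,t')$ with $\phi=c|t-t'|/(K\tau)$. Multiply the equation of $G_n$ by $(1+iK)e^{2\phi}\overline{G_n}$, integrate and take the real part. For $c$ small the terms containing $\phi'$ are absorbed, and
\[
\tau^{-1}\|\tilde G\|_\infty^2\lesssim\|\tilde G'\|_2^2+\tau^{-2}\|\tilde G\|_2^2\lesssim K|\tilde G(t')| .
\]
Hence $|G_n(t,t')|\lesssim K\tau e^{-c|t-t'|/K\tau}$. Since $\partial_nG_n=-2n\,G_n\circ G_n$, the variation of $n\mapsto G_n(t,t')$ on $I$ is $\lesssim K^3\tau e^{-c|t-t'|/2K\tau}$. We apply Stechkin's theorem for fixed $t,t'$, then Young's inequality in $t$. The area element $e^{-2t}dt\,d\theta$ only contributes the factor $e^{-t/2-3t'/2}\le1$. The resulting bound is $K^4\tau^2$.
\end{proof}

\subsection{Multiply reflected waves}

We now consider the frequencies $n\in I=[\lambda-2M,\lambda-M)$, under the assumptions
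\begin{equation}\label{hyp}
\lambda^{1/3+\epsilon}\le M\le\lambda/2,\qquad|z-\lambda|\le c_1M,\qquad v\ge\lambda^{-2/\epsilon},
\end{equation}
where $c_1$ is a small absolute constant. Set
\[
\alpha=(M/\lambda)^{1/2},\qquad\mu=\lambda\alpha^3\ge\lambda^{\epsilon},\qquad d=\min(\alpha,1/v).
\]
The rays under consideration meet the boundary at an angle $\simeq\alpha$, and they are damped after a length $1/v$. Let $R_0$ be the resolvent of $\R^2$ at $z^2$, whose kernel is $\frac i4H_0^{(1)}(z|x-y|)$, and let $\Omega'=\{|x|\le1+\alpha^2\}$.

\begin{lemma}\label{free}
Under \eqref{hyp}, $\|1_{\Omega'}R_0\Pi_I1_{\Omega'}\|\lesssim(\lambda/v)^\epsilon\,d/\lambda$.
\end{lemma}

\begin{proof}
Decompose the kernel dyadically in $\rho=|x-y|$. The part $\rho\le1/\lambda$ has norm $\lesssim\lambda^{-2}$. By \eqref{csconv}, the part $\rho\simeq\rho_0\geq1/\lambda$ has norm $\lesssim(\lambda\rho_0)^\epsilon e^{-cv\rho_0}\rho_0/\lambda$. Summing over $\rho_0\lesssim\alpha$ gives the required bound.

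It remains to see that the part $\rho\ge20\alpha$ contributes $O(\lambda^{-\infty})$. Fix $y$ and $|x|$, and let $\theta$ be the argument of $x$. Put $e=(x-y)/\rho$, $s=x\cdot e$, $s'=y\cdot e$ and $b=\partial_\theta\rho$. Then $|b|$ is the distance from the origin to the line through $x$ and $y$, and
\[
\partial_\theta b=ss'/\rho,\qquad\partial_\theta s=-bs'/\rho,\qquad\partial_\theta s'=-bs/\rho .
\]
Let $g=(1+\alpha^2)^2-b^2$. As $x,y\in\Omega'$ and $s-s'=\rho$, we have $g\ge\max(s^2,s'^2)\ge\rho^2/4\geq100\alpha^2$. By induction $|\partial_\theta^mb|\lesssim g\rho^{-m}$ for $m\ge1$. For $n\in I$,
\[
n-|b|\re z\ge\lambda(g/3-5\alpha^2)\gtrsim\lambda g .
\]
The $n$-th Fourier coefficient of the kernel is an integral with phase $\rho\re z-n\theta$, whose amplitude has derivatives $O(\rho^{-m})$. Each integration by parts gains $(\lambda g\rho)^{-1}\lesssim\mu^{-1}$.
\end{proof}

\begin{prop}\label{transversal}
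Under \eqref{hyp}, $\|R(z)\Pi_I\|\lesssim(\lambda/v)^{4\epsilon}(\lambda v)^{-1}$.
\end{prop}

\begin{proof}
\emph{Step 1: a source outside the disc.} We write the reflected wave as a free wave emitted from a thin exterior annulus, where there is no caustic. Let $f=\Pi_If$ be supported in $\Omega$ and $u=R_0f$. Put $\tau=\alpha d$ and $r_x=1+\tau x$ for $x\in[0,1]$. Fix $y\in[0,1]$ such that $G=u(r_y,\cdot)$ satisfies
\begin{equation}\label{trace}
\|G\|_{L^4(\T)}\le\tau^{-1/4}\|u\|_{L^4(\Omega')} .
\end{equation}
Write $H_n=H_n^{(1)}$. On the $n$-th mode, $R_0$ has kernel $\frac{i\pi}2J_n(zr_<)H_n(zr_>)$ with respect to $r'dr'$. Hence
\[
(u-R(z)f)_n(r)=\frac{J_n(zr)}{J_n(z)}\,\frac{H_n(z)}{H_n(zr_y)}\,G_n\qquad(r\le1).
\]
This equals $(R_0F)_n(r)$, where $F$ is supported in $1\le r\le1+\tau$ and
\[
F_n(r_x)=\frac2{i\pi\tau r_x}\,m(x,n)G_n,\qquad m(x,n)=\frac{H_n(z)}{J_n(z)H_n(zr_x)H_n(zr_y)} .
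\]
We shall prove
\begin{equation}\label{mbound}
\|m(x,D_\theta)G\|_{L^4([0,1]\times\T)}\lesssim(\lambda/v)^{2\epsilon}\,\frac{\lambda\alpha}{dv}\,\|G\|_{L^4(\T)} .
\end{equation}
With \eqref{trace} this gives $\|F\|_4\lesssim(\lambda/v)^{2\epsilon}\lambda d^{-2}v^{-1}\|u\|_{L^4(\Omega')}$. Two applications of Lemma \ref{free} then prove the proposition, since $d\le1/v$.

\emph{Step 2: expansion in reflections.} With $S=H_n^{(1)}(z)/H_n^{(2)}(z)$ we have
\[
m=\frac{2}{H_n^{(1)}(z)H_n^{(2)}(z)}\;\frac{H_n(z)}{H_n(zr_x)}\;\frac{H_n(z)}{H_n(zr_y)}\;\frac1{1+S}.
\]
Put $n=\lambda-M\xi$ and let $\xi$ vary in $[\frac12,\frac52]$. We insert Debye's expansions \eqref{debye}, with so many terms that the remainders are negligible. This is possible because $\mu\ge\lambda^\epsilon$ and $v\ge\lambda^{-2/\epsilon}$. The main terms are holomorphic in polydiscs of radius $\simeq M$, so Cauchy's inequalities control their derivatives.

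First, $S=-ie^{2i\tilde\Theta(z,n)}$ with $\tilde\Theta=\Theta+\frac1{2i}\log(h_+/h_-)$. This function is real for real arguments, and of size $O(\mu)$. Its derivatives $\partial_z\tilde\Theta$ and $\partial_n^2\tilde\Theta$ have real parts $\simeq\alpha$ and $\simeq(\lambda\alpha)^{-1}$. Therefore
\[
2\tilde\Theta(z,n)=\mu\vartheta(\xi)+iv\alpha\gamma(\xi),\qquad\vartheta''\simeq1,\quad\gamma\simeq1,
\]
with $\vartheta,\gamma$ real and bounded in $C^\infty$.

Next, let $\sigma=d/\alpha\le1$. Then $\sigma\mu=Md$ lies between $1$ and $\lambda/v$. The function
\[
\Theta(zr_x,n)-\Theta(z,n)=\int_1^{r_x}\sqrt{z^2r^2-n^2}\,\frac{dr}r
\]
is $O(\tau\lambda\alpha)=O(\sigma\mu)$, and its imaginary part is $O(\tau v/\alpha)=O(1)$. The same bounds hold for all derivatives in $(x,\xi)$. The real part of its derivative $\partial_x\partial_\xi^2$ has size $\simeq\sigma\mu$. Summing the geometric series, we obtain
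\[
m=\lambda\alpha\sum_{j\ge0}a_j(x,\xi)\,e^{i\sigma\mu\varphi(x,\xi)}e^{ij\mu\vartheta(\xi)},\qquad|a_j|+|\partial_\xi a_j|\lesssim e^{-cjv\alpha},
\]
where $\varphi$ is real, bounded in $C^\infty$, and $|\partial_x\partial_\xi^2\varphi|\simeq1$.

\emph{Step 3: averaging over the reflections.} Let $\xi(D)=(\lambda-D_\theta)/M$ and
\[
N(t)=\|e^{it\mu\vartheta(\xi(D))}G\|_{L^4(\T)} .
\]
We apply Lemma \ref{ls} twice. The first time, take $t\in[C\sigma,2C\sigma]$ with $C$ large, and the phase $\sigma\mu\varphi-t\mu\vartheta$. After removing $a_j$ by Stechkin's theorem, we find that the $j$-th term of the series, applied to $G$, has norm $\lesssim(\lambda/v)^\epsilon e^{-cjv\alpha}N(j+t)$. We average in $t$ and sum in $j$. Since $\sigma\le1$ and $\sigma v\alpha\le1$, the left side of \eqref{mbound} is
\[
\lesssim\lambda\alpha\,(\lambda/v)^\epsilon\,\sigma^{-1}\int_0^\infty e^{-ctv\alpha}N(t)\,dt .
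\]
The second time, take the phase $t\mu\vartheta$ with $t$ in a dyadic interval. For $t\mu\le1$ Stechkin's theorem suffices. We get $\int_0^TN(t)\,dt\lesssim T(T\mu)^\epsilon\|G\|_4$ whenever $T\mu\ge1$. The last integral is therefore $\lesssim(M/v)^\epsilon(v\alpha)^{-1}\|G\|_4$. As $\sigma\alpha=d$, this proves \eqref{mbound}.
\end{proof}

\subsection{Proof of part 1 of Theorem \ref{thm1}}

\begin{proof}[Proof of Proposition \ref{window}]
It is enough to obtain the bound $(\lambda/w)^{C\epsilon}$ for small $\epsilon$. Sobolev's inequality gives $\|\chi(A/w)\|\lesssim\lambda^{1/2}$, so we may assume $w\ge\lambda^{-1/\epsilon}$. By symmetry we consider only $n\ge0$. The positive zeros $j_{n,k}$ of $J_n$ exceed $n$, so only $n\le\lambda+w$ occurs.

Let $M_0$ be the smallest number $2^{-i}\lambda$ which exceeds both $3w/c_1$ and $\lambda^{1/3+\epsilon}$. We split the frequencies into $I_0=[\lambda-M_0,\lambda+M_0]$ and $O(\log(\lambda/w))$ intervals $[\lambda-2M,\lambda-M)$ with $M_0\le M\le\lambda/2$. If $\tilde\chi$ is an almost analytic extension of $\chi$, supported in $|\zeta|\le2$, the Helffer--Sj\"ostrand formula reads
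\[
\chi(A/w)=\frac{2\lambda w}\pi\int\bar\partial\tilde\chi(\zeta)\,R(z)\,d^2\zeta,\qquad z^2=\lambda^2+2\lambda w\zeta .
\]
Here $|z-\lambda|\le3w$ and $|\im z|\simeq w|\im\zeta|$. The region $|\im\zeta|\le1/\lambda$ is negligible, by the $L^2\to H^2$ bound for $R(z)$. The case $\im z<0$ follows from the case $\im z>0$ by conjugation and reflection. Hence Proposition \ref{transversal} handles all the intervals except $I_0$.

For $I_0$, Lemma \ref{glancing} gives the bound $(M_0/w)^3$. This is enough if $w\ge w_1:=\lambda^{1/3-\epsilon}$. Suppose that $w<w_1$, and let $n\in I_0$. By Sturm's comparison theorem, the zeros $j_{n,k}\le\lambda+M_0$ are separated by $\gtrsim(\lambda/M_0)^{1/2}\gg w_1$. So if $\chi_1\in C_0^\infty(-2,2)$ equals $1$ on $[-1,1]$,
\[
\chi(A/w)\Pi_{I_0}=m_0(D_\theta)\,\chi_1(A/w_1)\Pi_{I_0},\qquad m_0(n)=\sum_k\chi\Big(\frac{j_{n,k}^2-\lambda^2}{2\lambda w}\Big).
\]
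Only $O(\lambda^{2\epsilon})$ values of $k$ contribute, and $j_{n,k}$ increases with $n$. Thus $m_0$ has variation $O(\lambda^{2\epsilon})$ on $I_0$, and we are back to the case $w\simeq w_1$.
\end{proof}

Now write $(1-s)_+^\delta=\chi_0(s)+\sum_{j\ge j_0}2^{-j\delta}\chi(2^j(s-1))$ for $s\ge0$, with $\chi_0$ and $\chi$ smooth and compactly supported. The operator $\chi_0(-\Delta/\lambda^2)$ is uniformly bounded on $L^4$, by the Gaussian bound for the heat kernel. The other terms are summed with Proposition \ref{window}. Hence $\delta_\Omega(4)=0$. Since $\delta_\Omega(\infty)\le\frac12$, convexity and duality give $\delta_\Omega\le\delta_0$. The reverse inequality is in Proposition \ref{known}.

\section{Gaussian beams with many reflections}\label{beams}

In this section $2<p<\infty$, and $\kappa$ is the curvature of $\partial\Omega$, positive on convex parts.

\subsection{Construction of the approximate solution}

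Consider a billiard trajectory $x(s)$, $0\le s\le L$, parametrized by arclength. Let $s_1<\dots<s_J$ be the reflection times, $\theta_j$ the angles with the boundary and $\kappa_j$ the curvatures at the reflection points. Put $s_0=0$ and $s_{J+1}=L$. Let $Q(s)$ be the complex Jacobi field with $Q(0)=1$ and $Q'(0)=i$. It is continuous, affine on each segment, and
\begin{equation}\label{mirror}
Q'(s_j+)-Q'(s_j-)=-\frac{2\kappa_j}{\sin\theta_j}Q(s_j),\qquad\im(\overline QQ')=1 .
\end{equation}
Fix a small $c_0>0$. We say that the trajectory is \emph{$M$-regular} if $s_{j+1}-s_j\ge c_0$ for all $j$ and
\[
L\le M,\qquad|Q|+|Q'|\le M,\qquad\dist(x(s),\partial\Omega)\ge M^{-1}\min\big(c_0,\min_j|s-s_j|\big).
\]
In that case $|Q|\ge1/M$ and $\sin\theta_j\ge1/M$.

Along the $j$-th segment we use orthonormal coordinates $(s,y)$, the segment being $\{y=0,\ s_j<s<s_{j+1}\}$. The \emph{$j$-th tube} is the component of $\Omega\cap\{|y|<3\lambda^{-2/5},\ 0<s<L\}$ which contains this segment. Let $\chi_1\in C_0^\infty(-2,2)$ equal $1$ on $[-1,1]$. In the $j$-th tube we set
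\[
u_j=\lambda^{1/4}Q(s)^{-1/2}\exp\Big(i\lambda\Big(s+\frac{Q'(s)}{2Q(s)}y^2\Big)\Big)\chi_1(\lambda^{2/5}y),
\]
with a continuous branch of the square root, and $u_j=0$ elsewhere. Apart from the cutoff, $|u_j|=\lambda^{1/4}|Q|^{-1/2}e^{-\lambda y^2/2|Q|^2}$. For a function $\psi$ of one variable, let
\[
B\psi=\sum_j(-1)^j\psi(s)u_j .
\]

\begin{lemma}\label{beam}
There is an absolute constant $C_0$ with the following property. Suppose that the trajectory is $M$-regular, with $M$ large and $\lambda\ge M^{C_0}$. If $t\ge0$ and both $\psi$ and $\psi(\cdot-t)$ are supported in $[c_0/10,L-c_0/10]$, then
\[
\|e^{-itA}B\psi-B\psi(\cdot-t)\|_{L^2}\le\lambda^{-2/5}\|\psi\|_{C^4}.
\]
\end{lemma}

\begin{proof}
Let $\|\psi\|_{C^4}=1$. Below, $C$ denotes absolute constants. The cutoff $\chi_1$ only produces errors $O(\lambda^{-\infty})$. Without it, $V=e^{-i\lambda s}u_j$ solves $2i\lambda\partial_sV+\partial_y^2V=0$. Hence, inside the tube,
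\[
A(\psi u_j)=-i\psi'u_j+O_{L^2}(M^C\lambda^{-1}).
\]

We now correct the boundary values. Let $\omega$ be the arclength on $\partial\Omega$, measured from $x(s_j)$. On the boundary, the incoming $(-)$ and outgoing $(+)$ coordinates satisfy
\[
s^\pm-s_j=\omega\cos\theta_j\pm\tfrac12\kappa_j\omega^2\sin\theta_j+O(\omega^3),\qquad(y^\pm)^2=\omega^2\sin^2\theta_j+O(\omega^3).
\]
By \eqref{mirror}, the phases of $u_{j-1}$ and $u_j$ differ there by $O(M^C\lambda\omega^3)$. The amplitudes differ by $O(M^C\lambda^{1/4}\omega)$. In the outgoing coordinates, the trace of $\psi u_{j-1}-\psi u_j$ is therefore $e^{i\lambda s}b_j(y)$, where $b_j$ is supported in $|y|<3\lambda^{-2/5}$ and
\[
\|\partial_y^kb_j\|_{L^2}\le M^C\lambda^{(k-1)/2},\qquad k\le2 .
\]
In the $j$-th tube we add to $B\psi$ the function $(-1)^je^{i\lambda s}b_j(y)\chi_1(4(s-s_j)/c_0)$. This function and its image under $A$ are both $O_{L^2}(M^C\lambda^{-1/2})$.

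We obtain a linear map $\tilde B$ with values in $H^2\cap H^1_0$, such that $\tilde B\psi-B\psi$ and $A\tilde B\psi+i\tilde B\psi'$ are $O_{L^2}(M^C\lambda^{-1/2})$. As $t\le M$, Duhamel's formula concludes the proof.
\end{proof}

\subsection{Lower bounds for the critical index}

If $\Omega$ is convex, the billiard map $\mathcal B$ is a diffeomorphism of the open annulus $\partial\Omega\times(0,\pi)$. We call a forward orbit $z_j=\mathcal B^j(z_0)$ \emph{transversal} if it stays in a compact subset of this annulus, and we write $N_j=\|D\mathcal B^j(z_0)\|$. The real and imaginary parts of $Q$ form a basis of Jacobi fields. Hence, on the $j$-th segment of a transversal orbit, $|Q|+|Q'|\simeq N_j$.

\begin{prop}\label{lower}
One has $\delta_\Omega(p)>0$ in each of the following cases.
\begin{itemize}
\item[(a)] $\Omega$ is not convex.
\item[(b)] $\Omega$ is convex and has a transversal orbit along which $N_j$ is not polynomially bounded.
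\item[(c)] $\Omega$ is convex, $p>10/3$, and there is a transversal orbit with $N_j\gtrsim j^{3/2}$ and $\inf_{j\ge1}|z_j-z_0|>0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\delta_\Omega(p)<\delta<1$. We must bound $\delta$ from below. Fix a bump function $\psi\ge0$ with small support in the middle of the first segment, so that $\|B\psi\|_{p'}\simeq\lambda^{-\beta/2}$. For $\rho\in C_0^\infty(\R)$, $\rho\geq0$, we put $\chi(\tau)=\int\rho(t)e^{-it\tau}dt$. The errors in Lemma \ref{beam} will be negligible in $L^{p'}$, because $\beta/2<2/5$.

\emph{One segment.} Take $\rho$ with small support near $0$, and $t$ such that $\Psi=(\rho*\psi)(\cdot-t)$ is supported inside the last segment. Let $N$ be the size of $|Q|+|Q'|$ on that segment. By Lemma \ref{beam}, $e^{-itA}\chi(A)B\psi=B\Psi+O_{L^2}(\lambda^{-2/5})$. Since $Q$ is affine, $\|B\Psi\|_{p'}\gtrsim\lambda^{-\beta/2}N^\beta$. With $\lambda=M^{C_0}$, Lemma \ref{mult} gives
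\begin{equation}\label{single}
N^\beta\lesssim(1+L)^2M^{C_0\delta}.
\end{equation}

In case (a) there is a boundary point with $\kappa<0$. Take a short trajectory with one reflection, at this point, with $\sin\theta_1=1/M$. Locally it lies on one side of the tangent line and the boundary lies on the other, so it is $CM$-regular. By \eqref{mirror}, $N\simeq M$. Letting $M\to\infty$ in \eqref{single} gives $\delta\ge\beta/C_0$.

In case (b) there are infinitely many $j$ with $N_j=\max_{i\le j}N_i\ge j^{4/\beta}$. Stop the trajectory after the $j$-th segment and take $M=CN_j$. Then \eqref{single} gives $\delta\ge\beta/(2C_0)$.

\emph{Many segments.} In case (c) we may assume, by (b), that $N_j\lesssim j^K$ for some $K$. Let $T$ be large. Take $L\simeq 5T$, $M=CT^K$ and $\lambda=T^{C_2}$, where $C_2$ is large and depends only on $K$ and $p$.

We first check that the points $z_j$ with $s_j\le L$ are $T^{-C_1}$-separated, where $C_1=4K+3$. As $\mathcal B$ preserves an area form, its differential between any two of these times is $O(T^{2K})$. Suppose that $i<j$ and $|z_j-z_i|\le T^{-C_1}$. The differences $e_k=z_{j-k}-z_{i-k}$ satisfy
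\[
|e_k|\lesssim T^{2K}\Big(|e_0|+\sum_{l<k}|e_l|^2\Big).
\]
By induction $|e_k|\lesssim T^{2K}|e_0|$. For $k=i$ this contradicts the hypothesis on the orbit.

Take $\rho$ supported in $[1,4]$ and equal to $1$ on $[\frac32,\frac72]$. By Lemma \ref{beam}, $\chi(TA)B\psi=B\Psi+O_{L^2}(\lambda^{-2/5})$, where $\Psi(s)=\int\rho(t)\psi(s-tT)dt$ equals $T^{-1}\int\psi$ on $[2T,3T]$. There are $\simeq T$ segments in $2T\le s\le3T$. Inside each of them, choose a bump function $\zeta_j\ge0$ on an interval of fixed length where $|Q|\gtrsim T^{3/2}$. Set $f=\sum(-1)^j\zeta_j(s)u_j$.

Two tubes which cross at an angle $\ge T^{-C_1-1}$ have an intersection of area $O(T^{C_1+1}\lambda^{-4/5})$. Outside these intersections, a point belongs to at most two tubes, and then they are travelled in opposite directions. Indeed, otherwise two of the $z_j$ would be $O(T^{-C_1-1})$-close. It follows that
\[
\|f\|_p\lesssim T^{1/p}\lambda^{\beta/2}T^{-3\beta/2}.
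\]
Moreover $\langle\Psi u_i,\zeta_ju_j\rangle=O(\lambda^{-1/5})$ for $i\ne j$. For crossing tubes this follows from the area bound, and for opposite tubes from one integration by parts in $s$. Each diagonal term is $\simeq1/T$, so $|\langle\chi(TA)B\psi,f\rangle|\gtrsim1$. Lemma \ref{mult} now gives
\[
T^{3\beta/2-1/p}\lesssim(T\lambda)^\delta=T^{(1+C_2)\delta}.
\]
The exponent on the left is $\frac34-\frac5{2p}$, which is positive for $p>10/3$.
\end{proof}

\section{End of the proof of Theorem \ref{thm1}}\label{billiard}

Part 3 follows from cases (a) and (b) of Proposition \ref{lower}, by duality and Proposition \ref{known}. Part 2 follows from case (c) and the next statement, in which the curvature is allowed to vanish.

\begin{prop}\label{rigid}
If $\Omega$ is convex and is not a disc, there is a transversal orbit with $N_j\gtrsim j^{3/2}$ and $\inf_{j\ge1}|z_j-z_0|>0$.
\end{prop}

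We normalize the perimeter to be $1$, and parametrize $\partial\Omega$ by arclength $x\in\R$ modulo $1$. For $0\le x'-x\le1$, let $\ell(x,x')$ be the length of the chord from $x$ to $x'$. We extend it by $\ell=x'-x$ for $x'\le x$, and by $\ell=1-(x'-x)$ for $x'\ge x+1$. The resulting function is $C^2$ on $\R^2$.

Call a step $(x,x')$ \emph{proper} if $0<x'-x<1$ and the chord is not contained in $\partial\Omega$. For a proper step with angles $\theta,\theta'$,
\begin{equation}\label{gen}
\partial_1\ell=-\cos\theta,\quad\partial_2\ell=\cos\theta',\quad\partial_1\partial_2\ell=\frac{\sin\theta\sin\theta'}\ell>0,\quad\partial_1^2\ell=\frac{\sin^2\theta}\ell-\kappa(x)\sin\theta,
\end{equation}
and symmetrically for $\partial_2^2\ell$. For the other steps, $\partial_2\ell=-\partial_1\ell=\pm1$ and $\partial_1\partial_2\ell=0$.

\subsection{Maximizing orbits}

Let $-1<c<1$. A \emph{solution} is a continuous $1$-periodic function $u$ such that, for some constant $a$,
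\begin{equation}\label{kam}
u(x)+a=\max_{x'\in\R}\big\{\ell(x,x')-c(x'-x)+u(x')\big\}.
\end{equation}
The right side is $2$-Lipschitz and depends continuously on $u$. So solutions exist, by Schauder's theorem applied modulo constants. Iterating \eqref{kam} shows that $a$ depends only on $c$.

Let $\Phi(x)$ be the set of maximizers in \eqref{kam}. If $x_{j+1}\in\Phi(x_j)$ for all $j\ge0$, each finite piece of the sequence maximizes $\sum\ell(x_j,x_{j+1})$ among sequences with the same endpoints. In particular
\begin{equation}\label{el}
\partial_2\ell(x_{j-1},x_j)+\partial_1\ell(x_j,x_{j+1})=0,\qquad j\ge1 .
\end{equation}

\begin{lemma}\label{mono}
All steps $(x,x')$ with $x'\in\Phi(x)$ are proper, and they form a compact set modulo translations. If $x<y$, $x'\in\Phi(x)$ and $y'\in\Phi(y)$, then $x'<y'$.
\end{lemma}

\begin{proof}
Inscribe an $m$-gon with perimeter $P>|c|$. Going around it in the two directions gives $ma\ge P-c$ and $ma\ge P-c(m-1)$. So $a>0$ and $a>-c$.

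Suppose that a maximizing step has $\partial_2\ell=1$, and continue it to a sequence as above. By \eqref{el}, all the following steps have $\partial_2\ell=1$, and thus $\ell=x_{j+1}-x_j$. Such steps cannot cross a point of positive curvature in the forward direction, so $x_j-x_0\le1$. Summing \eqref{kam} along the sequence gives $ja\le O(1)$, a contradiction. In the same way, a step with $\partial_2\ell=-1$ leads to $j-(x_j-x_0)\le1$ and to $a\le-c$. Compactness holds because the graph of $\Phi$ is closed.

Optimality gives $\ell(x,x')+\ell(y,y')\ge\ell(x,y')+\ell(y,x')$. This excludes $y'<x'$, because $\partial_1\partial_2\ell$ is nonnegative, and positive at $(x,x')$. If $x'=y'$, then \eqref{el} gives $\partial_2\ell(x,x')=\partial_2\ell(y,x')$, which is excluded for the same reason.
\end{proof}

Thus the sequences above are transversal billiard orbits.

\begin{lemma}\label{gap}
If, for some solution, $\Phi(x_*)$ contains more than one point, then the conclusion of Proposition \ref{rigid} holds.
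\end{lemma}

\begin{proof}
The map $\phi=\min\Phi$ is strictly increasing and commutes with integer translations. Its range misses the interval $W=(\min\Phi(x_*),\max\Phi(x_*))$ and its translates. So the sets $\phi^j(W)$, $j\ge0$, are pairwise disjoint modulo $1$, and
\[
\sum_{j\ge0}\int_W(\phi^j)'\,dx\le\sum_{j\geq0}|\phi^j(W)|\le1 .
\]
Choose $x_0\in W$ such that all the derivatives $S_j=(\phi^j)'(x_0)$ exist and $\sum S_j<\infty$. The orbit $x_j=\phi^j(x_0)$ never returns to $W$ modulo $1$.

Differentiating \eqref{el}, we see that $S_j$ solves the Jacobi equation
\[
b_{j-1}S_{j-1}+a_jS_j+b_jS_{j+1}=0,\qquad b_j=\partial_1\partial_2\ell(x_j,x_{j+1})\simeq1 .
\]
We have $S_0=1$ and $S_j\ge0$. If one $S_j$ vanished, its neighbours would vanish too, and then all of them. So $S_j>0$. Since the Wronskian is constant, the solution with $J_0=0$ and $J_1=1$ is
\[
J_j=b_0S_j\sum_{i<j}\frac1{b_iS_iS_{i+1}} .
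\]
The last term of the sum for $J_{j+1}$ shows that $J_{j+1}\gtrsim1/S_j$. By H\"older's inequality,
\[
\sum_{i<j}\frac1{S_iS_{i+1}}\ge j^3\Big(\sum_{i<j}\sqrt{S_iS_{i+1}}\Big)^{-2}\gtrsim j^3 .
\]
Hence $N_j^2\gtrsim J_jJ_{j+1}\gtrsim j^3$.
\end{proof}

\subsection{The remaining case is the disc}

Assume now that $\Phi$ is single-valued, for every $c$ and every solution $u$. Then each $u$ is $C^1$, and the maximizing orbit starting from $x$ has $\cos\theta=c-u'(x)$. We claim that almost every billiard orbit arises in this way.

The function $c-u'$ has mean $c$ and values in $(-1,1)$. So it tends to $\pm1$ in $L^1$ as $c\to\pm1$, and almost everywhere along a sequence. Fix a point $x_0$ at which both convergences hold, and any $y_0\in(-1,1)$. Let $C^\pm$ be the set of $c$ for which some solution has $\pm(c-u'(x_0)-y_0)\ge0$. These two sets are nonempty and cover $(-1,1)$. They are relatively closed, because solutions are equi-Lipschitz and limits of maximizers are maximizers. So they have a common point $c$.

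Let $u_\pm$ be corresponding solutions, normalized by $u_\pm(x_0)=0$. Then $\max(u_+,u_-)$ is a solution, hence differentiable at $x_0$. This forces $c-u'_\pm(x_0)=y_0$, and proves the claim.

Along almost every orbit, the second variation of the length is therefore nonpositive. We test it on the variation $\delta x_j=1$ for $1\le j\le m$, and drop the two nonnegative end terms. By \eqref{gen},
\[
\sum_{j=1}^{m-1}\frac{(\sin\theta_j+\sin\theta_{j+1})^2}{\ell(x_j,x_{j+1})}\le2\sum_{j=1}^m\kappa(x_j)\sin\theta_j .
\]
Integrate against the invariant measure $d\mu=\sin\theta\,d\theta\,dx$, divide by $m$ and let $m\to\infty$. We obtain
\[
\int\frac{(\sin\theta+\sin\theta')^2}\ell\,d\mu\le2\int\kappa\sin\theta\,d\mu=2\pi^2 .
\]
On the other hand $\int(\sin\theta+\sin\theta')\,d\mu=\pi$, and $\int\ell\,d\mu=2\pi|\Omega|$ by Santal\'o's formula. The Cauchy--Schwarz inequality gives $1\le4\pi|\Omega|$. Since the perimeter is $1$, equality holds in the isoperimetric inequality, and $\Omega$ is a disc.

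This proves Proposition \ref{rigid}, and with it Theorem \ref{thm1}.

\section{Gallery modes at an inflection point}\label{inflection}

We now prove Theorem \ref{thm2}. By Proposition \ref{known} and duality, it suffices to construct a domain with $\delta_\Omega(p)\ge\frac23\beta$ for $2<p<\infty$. A gallery wave of width $\lambda^{-2/3}$ will leave the boundary at an inflection point. It will then be spread over a region of size $1$ by $O(\log\lambda)$ reflections between two obstacles.

\subsection{The domain}

Consider a hyperbola. A ray between the two branches which is aimed at one focus is reflected into a ray aimed at the other focus. Take a line through one focus, making a small nonzero angle with the axis. Its successive reflections converge to the segment joining the two vertices.

Choose two smooth strictly convex obstacles whose boundaries contain arcs of the two branches, and all these reflection points in particular. We take the second obstacle small enough to miss the incoming line. Let $O$ be a point far back on this line. The outer boundary of $\Omega$ is a smooth curve which surrounds the obstacles and the ray issued from $O$. We require that it be tangent to this ray at $O$, and that its curvature near $O$ be
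\[
\kappa(s)=-s,\qquad|s|\le s_0 .
\]
Here $s$ is the arclength from $O$, increasing in the direction of the ray.

Consider the rays issued from $O$ at a small angle $\phi$ with this ray. There are numbers $\Lambda_j\gtrsim e^{cj}$, with $\Lambda_{j+1}\simeq\Lambda_j$, such that the following holds for $j\geq1$. Between their $j$-th and $(j+1)$-th reflections, the rays with $|\phi|\le c/\Lambda_j$ simply cover a region $\Omega_j$. Let $\phi_j(x)$ be the initial angle of the ray through $x\in\Omega_j$, and $\varphi_j(x)$ its length up to $x$. Then, uniformly in $j$,
\begin{equation}\label{ikawa}
\nabla\varphi_j\text{ and }\Lambda_j\phi_j\text{ are bounded in }C^\infty(\overline{\Omega_j}),\qquad|\nabla\phi_j|\simeq\Lambda_j .
\end{equation}
These are the usual bounds for reflected phases between convex obstacles \cite{ik}. Indeed, the wave fronts stay strictly convex, so there are no caustics. The fronts define curves in the unstable cone of the billiard map, and by the inclination lemma these curves stay bounded in $C^\infty$. The maps from each curve to the previous one are contractions bounded in $C^\infty$. All derivatives of their compositions are then bounded by a constant times the first derivative, which is $\simeq\Lambda_j^{-1}$.

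\subsection{The model problem}

Near $O$ let $y$ be the distance to $\partial\Omega$, so that the metric is $(1+sy)^2ds^2+dy^2$. Set $S=\lambda^{1/5}s$ and $Y=\lambda^{3/5}y$. For $V=\lambda^{3/10}v(S,Y)$, a direct computation gives
\begin{equation}\label{popov}
A(e^{i\lambda s}V)=e^{i\lambda s}\big(\lambda^{1/2}\mathcal Pv+\mathcal R\big),\qquad\mathcal P=-i\partial_S-\tfrac12\partial_Y^2-SY,
\end{equation}
where, for $y$ small,
\begin{equation}\label{rest}
|\mathcal R|\lesssim(\lambda s^2y^2+y)|V|+|s|y|\partial_sV|+\lambda^{-1}\big(|\partial_s^2V|+|\partial_sV|+|\partial_yV|\big).
\end{equation}
We measure errors in the norm
\[
[F]=\sum_{j\in\Z}\|F\|_{L^2([j,j+1]\times\R_+)} .
\]

\emph{Outgoing beams.} Fix $a\in C_0^\infty(-1,1)$ with $\|a\|_2=1$. For large $S$, let
\[
v_+=S^{-1/2}e^{i\Psi}a\Big(\frac{Y-S^3/6}S\Big),\qquad\Psi=-\frac{S^5}{40}+\frac{YS^2}2+\frac{(Y-S^3/6)^2}{2S} .
\]
Then $\|v_+(S)\|_{L^2_Y}=1$ and $\|\mathcal Pv_+(S)\|_{L^2_Y}=\|a''\|_2/(2S^2)$.

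\emph{Gallery modes.} Let $w(S)$ be smooth and positive, with $w=|S|^{-1/3}$ for $S\le-1$. The unitary change of unknown
\[
v=w^{-1/2}e^{iw'Y^2/2w}u(S,Z),\qquad Z=Y/w,
\]
turns $\mathcal P$ into $-i\partial_S+w^{-2}\mathcal H(S)$, where
\[
\mathcal H(S)=-\tfrac12\partial_Z^2-Sw^3Z+\tfrac12w^3w''Z^2 .
\]
For $S\le-1$ the potential is $Z+\frac29|S|^{-10/3}Z^2$. Let $e_k$ be the normalized Dirichlet eigenfunctions of $-\frac12\partial_Z^2+Z$ on $\R_+$, which are Airy functions, and $E_k$ the eigenvalues. A \emph{gallery wave} is a function $v_-$, defined for $S\le-1$, which corresponds to a finite sum
\[
u=\sum_{k\le K}c_k\exp\Big(-iE_k\int_{-1}^Sw^{-2}\Big)e_k(Z).
\]
It satisfies $\|\mathcal Pv_-(S)\|_{L^2_Y}\le C_K|S|^{-8/3}\|v_-\|_{L^2_Y}$.

\begin{lemma}\label{model}
For each small $\eta>0$ there is a smooth function $v$ on $\R\times[0,\infty)$, rapidly decreasing in $Y$, with $v(S,0)=0$ and $[\mathcal Pv]\lesssim\eta$. It equals $v_+$ for large $S$. For large $-S$ it equals a gallery wave with $\frac12\le\|v_-\|_{L^2_Y}\le2$.
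\end{lemma}

\begin{proof}
We choose, in this order, large constants $S_1\geq1/\eta$, $K$, $S_0$ and $Z_0$. Let $\zeta(S)$ go from $0$ to $1$ on $[S_1,S_1+1]$. On the interval $0<Z<Z_0$, with Dirichlet conditions at both ends, solve
\[
\mathcal Pv^1=i\zeta'v_+,\qquad v^1=0\text{ for }S\ge S_1+1 .
\]
The potential is bounded on this interval, so there is a solution in $C(H^2\cap H^1_0)\cap C^1(L^2)$. The function $v^2=v^1+\zeta v_+$ satisfies $\mathcal Pv^2=\zeta\mathcal Pv_+$. Its $L^2_Y$ norm is therefore $1+O(\eta)$ for all $S$.

Let $u$ correspond to $v^1$. Gronwall's lemma bounds $\|\partial_Zu\|_2+\|Zu\|_2$ on $[-1,S_1+1]$, independently of $Z_0$. For $S\le-1$ we have
\[
\frac d{dS}\langle\mathcal Hu,u\rangle=\langle(\partial_S\mathcal H)u,u\rangle\ge0 .
\]
Thus $\frac12\|\partial_Zu\|_2^2+\langle Zu,u\rangle\le E$ for all $S\le-1$, where $E$ depends only on $S_1$.

Choose $K$ with $E/E_K\le\eta^2$. At $S=-S_0$, the function $u$ is then within $\eta$ of its projection on $e_1,\dots,e_K$. Let $v_-$ be the gallery wave with this projection as its value at $-S_0$. Choose $S_0$ so large that $\mathcal Pv_-$, restricted to $S\le-S_0$, has norm $[\,\cdot\,]$ at most $\eta$.

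Now multiply $v^1$ by a smooth cutoff equal to $1$ for $Z\le Z_0/2$ and to $0$ for $Z\ge3Z_0/4$, and extend it by zero. If $Z_0$ is large, the bounds above show that this changes $v^1$ and $\mathcal Pv^1$ as little as we like on $[-S_0-1,S_1+1]$. By Duhamel's formula, $v^2-v_-=O_{L^2_Y}(\eta)$ on $[-S_0-1,-S_0]$. We glue $v^2$ to $v_-$ there with a cutoff in $S$, at a cost $O(\eta)$. Finally we regularize on a compact interval of $S$, by density in $C(H^2\cap H^1_0)\cap C^1(L^2)$.
\end{proof}

\subsection{The approximate solution}

Fix $\eta$ and $v$ as in Lemma \ref{model}. Error terms which are negative powers of $\lambda$ may depend on $v$. The constants in $O(\eta)$ do not.

Let $U_-=\lambda^{3/10}e^{i\lambda s}v(S,Y)$, cut off at a small fixed distance from the boundary. In the gallery region, $y$ has size $\lambda^{-3/5}|S|^{-1/3}$, and each $\partial_s$ applied to $V$ costs $\lambda^{1/5}|S|^{2/3}$. Hence \eqref{rest} gives $\|\mathcal R\|_{L^2_y}\lesssim\lambda^{-1/3}$ for $-s_0\le s\lesssim\lambda^{-1/5}$.

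Let $(\varphi_0,\phi_0)$ be the polar coordinates centered at $O$, with the angle measured from the central ray. For $j\geq0$, as long as $\Lambda_j\ll\lambda^{2/5}$ (with $\Lambda_0=1$), we set
\[
U_j=(-1)^je^{i\lambda\varphi_j}b_j,\qquad b_j=\lambda^{1/5}|\nabla\phi_j|^{1/2}a(\lambda^{2/5}\phi_j),
\]
on the corresponding ray segments, and $U_j=0$ elsewhere. On the obstacle where these segments end, $\varphi_j$, $\phi_j$ and $|\nabla\phi_j|$ agree with their counterparts of index $j+1$. So $U_j+U_{j+1}=0$ there. The field $|\nabla\phi_j|\nabla\varphi_j=\pm\nabla^\perp\phi_j$ is divergence free, so $b_j$ solves the transport equation and $|AU_j|=|\Delta b_j|/2\lambda$. By \eqref{ikawa}, this is $O_{L^2}(\lambda^{-1/5})$ at distance $\gtrsim1$ from $O$. Near $O$, the contribution of the circle $\varphi_0=r$ has norm $\lesssim\lambda^{-1/5}r^{-2}$.

In Cartesian coordinates centered at $O$, the point $(s,y)$ is
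\[
\Big(s-\frac{s^5}{40}+\frac{ys^2}2+\dots,\ \ y-\frac{s^3}6+\dots\Big).
\]
Consequently, on compact sets of $(S,Y)$ with $S>0$,
\begin{equation}\label{match}
\lambda(\varphi_0-s)=\Psi+O(\lambda^{-1/5}),\qquad\lambda^{-3/10}e^{-i\lambda s}U_0=v_++O(\lambda^{-1/5}),
\end{equation}
together with derivatives in $(S,Y)$. Take $S_2\ge1/\eta$ such that $v=v_+$ for $S\ge S_2$. Let $\zeta_1(S)$ go from $1$ to $0$ on $[S_2,S_2+1]$, and define
\[
B\psi=\zeta_1\psi(s)U_-+(1-\zeta_1)\psi(\varphi_0)U_0+\sum_{j\ge1}\psi(\varphi_j)U_j\ \in\ H^2\cap H^1_0 .
\]
Suppose that $\psi$ is supported in an interval of length $\leq s_0$, in the range where the pieces are defined, and that $|\psi^{(k)}|\lesssim\lambda^{k/5}$. The bounds above give
\begin{equation}\label{residual}
AB\psi+iB\psi'=\psi(s)\mathcal E_1+\psi(\varphi_0)\mathcal E_2+O_{L^2}(\lambda^{-1/10}).
\end{equation}
Here $\mathcal E_1=\zeta_1\lambda^{1/2}e^{i\lambda s}\mathcal Pv$, and $\mathcal E_2=(1-\zeta_1)AU_0$ restricted to a small fixed neighborhood of $O$. The commutator with $\zeta_1$ is $O_{L^2}(\lambda^{-1/10})$ by \eqref{match}.

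Cut $\mathcal E_1$ into slabs of length $\lambda^{-1/5}$ in $s$, and $\mathcal E_2$ into slabs of the same length in $\varphi_0$. Calling all these pieces $\mathcal E^{(l)}$, we have
\begin{equation}\label{slabs}
\sum_l\lambda^{-1/10}\|\mathcal E^{(l)}\|_{L^2}\lesssim[\mathcal Pv]+S_2^{-1}\lesssim\eta .
\end{equation}

\subsection{Proof of Theorem \ref{thm2}}

Fix $\psi\in C_0^\infty(-s_0,-s_0/2)$ with $\|\psi\|_2=1$. For $|m|\le\lambda^{1/5}$ let $\psi_m(s)=e^{ims}\psi(s)$. Choose $t=O(\log\lambda)$ such that $B\psi_m(\cdot-t)$ only involves indices $j$ for which $\Lambda_j$ is a small constant times $\lambda^{2/5}$. Put $g=B\psi_m$ and $f=B\psi_m(\cdot-t)$. Then
\begin{equation}\label{sizes}
\|g\|_2\simeq1,\qquad\|g\|_{p'}\lesssim\lambda^{-\frac23\beta},\qquad\|f\|_\infty\lesssim1 .
\end{equation}

We claim that, for a suitable $m$,
\begin{equation}\label{close}
\|e^{-itA}g-f\|_2\lesssim\eta .
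\end{equation}
We use Duhamel's formula and \eqref{residual}. The last term of \eqref{residual} contributes $O(\lambda^{-1/10}\log\lambda)$. A slab of $\mathcal E_1$ centered at $s_l$ contributes
\[
\Big\|\int_0^te^{-im\tau}e^{i\tau A}\big(e^{im(s-s_l)}\psi(s-\tau)\mathcal E^{(l)}\big)\,d\tau\Big\|_2,
\]
and similarly for $\mathcal E_2$, with $\varphi_0$ in place of $s$. Expand $e^{im(s-s_l)}$ in a power series, noting that $|m(s-s_l)|\le1$. To each term apply Plancherel's theorem in the variables $(\tau,m)$. We find that the mean of the last expression over $|m|\le\lambda^{1/5}$ is $\lesssim\lambda^{-1/10}\|\mathcal E^{(l)}\|_2$. By \eqref{slabs}, some $m$ satisfies \eqref{close}.

On the support of $g$, we have $\|\mathcal E_1\|_2=o(1)$. So \eqref{residual} also gives $\|(A-m)g\|_2\lesssim1$. If $\chi\in C_0^\infty(\R)$ equals $1$ on a large fixed interval, then $\|\chi(A-m)g-g\|_2\le\eta$. For $\eta$ small enough, we conclude that
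\[
|\langle e^{-itA}\chi(A-m)g,f\rangle|\gtrsim1 .
\]
Let $\delta_\Omega(p)<\delta<1$. By \eqref{sizes} and Lemma \ref{mult}, $\lambda^{\frac23\beta}\lesssim(\log\lambda)^2\lambda^\delta$. Hence $\delta\ge\frac23\beta$, and Theorem \ref{thm2} follows.

\section{Appendix}

\subsection{Spectral multipliers}\label{appmult}

\begin{lemma}\label{mult}
Let $\delta_\Omega(p)<\delta<1$ and $\chi\in\mathcal S(\R)$. For $\lambda,T\ge1$ and $|m|\le\lambda$, the norm of $\chi(T(A-m))$ on $L^p$ and on $L^{p'}$ is
\[
\lesssim(T\lambda)^\delta\max_{k\le2}\sup_\tau(1+|\tau|)^4|\chi^{(k)}(\tau)| .
\]
\end{lemma}

\begin{proof}
We have
\[
\chi(a)=c_\delta\int(\tau-a)_+^\delta F(\tau)\,d\tau,\qquad F(\tau)=\int_0^\infty\chi''(\tau+\sigma)\sigma^{-\delta}d\sigma .
\]
Integrating by parts twice in the region $\sigma\gtrsim1+|\tau|$, we see that $|F(\tau)|$ is at most $C(1+|\tau|)^{-2-\delta}$ times the seminorm in the statement. On the other hand, for $\tau'>-\lambda/2$,
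\[
(\tau'-A)_+^\delta=(\tau'+\lambda/2)^\delta\,S^\delta_{\sqrt{\lambda^2+2\lambda\tau'}},
\]
and the left side vanishes for the other $\tau'$. Taking $\tau'=m+\tau/T$, the norm of $(\tau-T(A-m))_+^\delta$ is $\lesssim T^\delta(\lambda+|\tau|)^\delta$. It remains to integrate in $\tau$.
\end{proof}

We recall how \eqref{cluster} implies the upper bound in Proposition \ref{known}, following \cite{so87,so02}. Let $p\ge8$. Decompose dyadically the Fourier transform of $(1-\tau^2/\lambda^2)_+^\delta$. We get pieces indexed by dyadic $w\in[1,\lambda]$, each bounded by
\[
C(w/\lambda)^\delta\big(1+||\tau|-\lambda|/w\big)^{-10}.
\]
For $w>1$ their Fourier transforms are supported in $|t|\lesssim1/w$. By finite speed of propagation, the corresponding operators have kernels supported in $|x-y|\lesssim1/w$. For $w=1$ this is automatic. By \eqref{cluster} and orthogonality, their $L^2\to L^p$ norms are $\lesssim(w/\lambda)^\delta w^{1/2}\lambda^{\delta_1}$. H\"older's inequality on discs of radius $1/w$ gives $L^p\to L^p$ norms $\lesssim(w/\lambda)^{\delta-\delta_1}$, which can be summed if $\delta>\delta_1(p)$. The range $2<p<8$ follows by convexity.

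\subsection{Oscillatory integrals}

We use the theorem of Carleson and Sj\"olin in the form given in \cite{ho}. Let $b\in C_0^\infty(\R^2\times\R)$, and let $\Psi(X,Y)$ be a real smooth phase with $\det(\partial_Y\nabla_X\Psi,\partial_Y^2\nabla_X\Psi)\ne0$ on the support of $b$. Then, for $\Lambda\ge1$ and $\epsilon>0$,
\begin{equation}\label{hormander}
\Big\|\int e^{i\Lambda\Psi(X,Y)}b(X,Y)h(Y)\,dY\Big\|_{L^4(\R^2)}\lesssim\Lambda^{-1/2+\epsilon}\|h\|_{L^4(\R)} .
\end{equation}
The constant is uniform when $b$ and $\Psi$ stay bounded in $C^\infty$, with a fixed support for $b$, and the determinant stays away from $0$. A classical consequence \cite{cs,ho} is that, for $b\in C_0^\infty(\R^2\setminus0)$,
\begin{equation}\label{csconv}
\|(e^{i\Lambda|\cdot|}b)*h\|_{L^4(\R^2)}\lesssim\Lambda^{-1/2+\epsilon}\|h\|_{L^4(\R^2)} .
\end{equation}
The next lemma is a variable coefficient version of the local smoothing estimate for the Schr\"odinger equation on the line, for which see \cite{ro}.

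\begin{lemma}\label{ls}
Let $\varphi$ be real and bounded in $C^\infty([0,1]\times[\frac12,\frac52])$, with $|\partial_\xi^2\varphi|\gtrsim1$ and $|\partial_x\partial_\xi^2\varphi|\gtrsim1$. Let $\xi(D)=(\lambda-D_\theta)/M$, and suppose that the frequencies of $G\in L^4(\T)$ satisfy $1\le\xi\le2$. Then, for $\Lambda\ge1$, uniformly in $\lambda$ and $M$,
\[
\|e^{i\Lambda\varphi(x,\xi(D))}G\|_{L^4([0,1]\times\T)}\lesssim\Lambda^\epsilon\|G\|_{L^4(\T)} .
\]
\end{lemma}

\begin{proof}
Insert a smooth cutoff in $\xi$. It suffices to prove the estimate on $\R$ instead of $\T$: one then applies it to $G$ truncated to a large number of periods. After a modulation and a dilation, the operator is the convolution in $\omega\in\R$ with
\[
k(x,\omega)=\frac1{2\pi}\int e^{i(\Lambda\varphi(x,\xi)-\omega\xi)}\chi(\xi)\,d\xi .
\]
By stationary phase,
\[
k=\Lambda^{-1/2}e^{i\Lambda\varphi^*(x,\omega/\Lambda)}b(x,\omega/\Lambda)+O\big((\Lambda+|\omega|)^{-2}\big),
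\]
where $\varphi^*$ is the critical value, and $b$ is compactly supported and bounded in $C^\infty$. We localize to intervals of length $\Lambda$ and rescale. The phase is then $\Psi=\varphi^*(X_1,X_2-Y)$. Its gradient is $\nabla_X\Psi=(\partial_x\varphi(X_1,\xi),-\xi)$, where $\xi$ is the critical point and $|\partial_Y\xi|\simeq1$. Since $|\partial_x\partial_\xi^2\varphi|\gtrsim1$, \eqref{hormander} applies. It gives the bound $\Lambda^{-1/2}\cdot\Lambda\cdot\Lambda^{-1/2+\epsilon}$.
\end{proof}

\subsection{Bessel functions}

Let
\[
q=\sqrt{\zeta^2-n^2},\qquad\Theta(\zeta,n)=q-n\arccos(n/\zeta),
\]
so that $\partial_\zeta\Theta=q/\zeta$ and $\partial_n^2\Theta=1/q$. Suppose that $n\ge0$, $|\zeta|\simeq\lambda$, $\re\zeta-n\simeq M$ and $|\im\zeta|\le M$, and that $\mu=M^{3/2}\lambda^{-1/2}$ is large. For every $K$, Debye's expansions read
\begin{equation}\label{debye}
H_n^{(1),(2)}(\zeta)=\Big(\frac2{\pi q}\Big)^{1/2}e^{\pm i(\Theta-\pi/4)}\big(h_\pm+O(\mu^{-K})\big),\qquad h_\pm=\sum_{k<K}\frac{(\pm i)^k}{q^k}P_k\Big(\frac{n^2}{q^2}\Big).
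\end{equation}
Here $P_k$ is a real polynomial of degree $k$ and $P_0=1$. In particular $h_\pm=1+O(1/\mu)$.

The uniformity of the remainder follows from the error bounds for the Liouville--Green approximation \cite[Chapter 10]{ol}, applied on the vertical half-lines from $\zeta$ to $\zeta\pm i\infty$. These are admissible paths because $\re(q/\zeta)>0$. Along them $|q|^{-1}(1+n^2/|q|^2)\lesssim1/\mu$, and the $K$-th term has variation $O(\mu^{-K})$.

\end{document}
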